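\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\btw{\between}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\Ad{\operatorname{Ad}}
\def\Fix{\operatorname{Fix}}
\def\Sym{\operatorname{Sym}}
\def\dist{\operatorname{dist}}
\def\dv{\operatorname{div}}
\def\Re{\operatorname{Re}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}

\begin{document}

\title[Free dimension and $L^2$-Betti numbers]{Microstates free dimension and $L^2$-Betti numbers of equivalence relations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

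\begin{abstract}
We compute Shlyakhtenko's microstates free dimension $\delta(R)$ for every finitely presented measure-preserving equivalence relation $R$. It equals $1+\beta_1(R)-\beta_0(R)$ if $R$ is sofic, and $-\infty$ otherwise. This applies to all free actions of finitely presented groups. The upper bound needs only a finite graphing, and sharpens the estimate of $\delta(R)$ by the cost. The lower bound comes from a theorem on finite $2$-complexes: after passing to a finite cover and discarding a small proportion of the $2$-cells, the rational cocycles that persist in all covers can be replaced by as many independent free generators. The same theorem bounds the sofic dimension from below.
\end{abstract}


\maketitle

\section{Introduction.}

Let $R$ be a measure-preserving equivalence relation on $[0,1]$, generated by automorphisms $\alpha_1,\dots,\alpha_n$. In \cite{Sh}, Shlyakhtenko used matrix microstates for the implementing unitaries to define an invariant $\delta(R)$, the free dimension of $R$. He proved that it is additive under free products, that it is at most the cost $C(R)$, and that it equals the cost when $R$ is treeable. He asked whether $\delta(R)=C(R)$ in general, and whether for a free action $\delta(R)$ depends only on the acting group.

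Gaboriau later defined the $L^2$-Betti numbers $\beta_i(R)$ and showed that
\[
b(R):=1+\beta_1(R)-\beta_0(R)\leq C(R);
\]
for a free action of $G$, these are the $L^2$-Betti numbers of $G$ \cite{Ga02}. For a finitely generated group, $b(G)$ equals the microstates-free dimension $\delta^*(G)$ \cite{MS} and bounds Voiculescu's microstates dimension $\delta_0(G)$ from above \cite{CS}; see \cite{Ju,HJK} for refinements. Lower bounds on microstates dimensions have been harder to obtain. Those known to us come from free products amalgamated over amenable objects \cite{Sh,BDJ,DKP}, or from analytic assumptions on derivations \cite{Sh09,Da}. We show that for equivalence relations the Betti numbers themselves provide the microstates.

The paper \cite{Sh} defines six versions of the free dimension, namely $\delta$, $\delta^\omega$, $\delta^\omega_\kappa$, $\delta_0$, $\delta_0^\omega$ and $\delta^\omega_{0,\kappa}$. In the following statement $\delta(R)$ is any one of them, computed for any finite graphing.

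\begin{thm*}
Let $R$ be a measure-preserving equivalence relation on $[0,1]$ with a finite graphing.
\begin{enumerate}
\item If $R$ is not sofic, then $\delta(R)=-\infty$.
\item If $R$ is sofic, then $1-\beta_0(R)\leq\delta(R)\leq 1+\beta_1(R)-\beta_0(R)$.
\item If $R$ is sofic and finitely presented, then
\[
\delta(R)=1+\beta_1(R)-\beta_0(R).
\]
\end{enumerate}
\end{thm*}

Finite presentation is meant in the measured sense (Definition \ref{def:fp}). It holds for free actions of finitely presented groups and for treeable relations of finite cost. So (3) contains Shlyakhtenko's computation, and it shows that all sofic free actions of a finitely presented group have the same free dimension. It also applies where the cost is not known. For finitely presented sofic relations, it identifies the question whether $\delta(R)=C(R)$ with Gaboriau's question whether $b(R)=C(R)$. The method further gives $s(R)\geq b(R)$ for the sofic dimension of \cite{DKP}, when $R$ is ergodic, sofic and finitely presented. We have not been able to remove finite presentation from (3), and we do not compute $\delta_0(G)$; see \S\ref{sec:open}.

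The main point is the lower bound in (3). A microstate is a nearly flat $U(d)$-connection on a finite graph that models $R$. The number $b(R)$ counts infinitesimal deformations of such a connection, and these need not integrate. We avoid integrating them. Instead we change the finite model, until there is a connection with values in a \emph{free group} which is flat on most short loops and sends a set of edges, of size about $b(R)$ per vertex, to distinct free generators (Theorem \ref{thm:cover}). Arbitrary unitaries can then be substituted for the generators.

The construction rests on Kielak's theorem about Novikov homology of RFRS groups \cite{Ki}, which we apply to an auxiliary group built from the finite model. Passing from Novikov homology to generation goes back to Sikorav \cite{Si}. Cutting a cyclic cover to obtain free quotients is due to Baumslag and Pride \cite{BP}; see also \cite{La}. Related methods were recently used for upper bounds on cost: elimination of edges along homomorphisms to $\Z$ in \cite{PW}, and Kielak's theorem in \cite{DS}. Our proof of the upper bound in (2) is a finite-dimensional counterpart of the Fisher information estimate in \cite{CS}.

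\section{Preliminaries and Notation.}

\subsection{Basic notation.}
We write $\lambda$ for Lebesgue measure, $B=L^\infty[0,1]$, and $\Delta_N\subset B$ for the step functions on $N$ equal intervals. The conditional expectations onto these algebras are $\EE_B$ and $\EE_N$. The normalized trace on $d\times d$ matrices is $\tr$, with norm $\|\cdot\|_2$, and $\mu$ is the Haar probability measure on a product of unitary groups. The relation $R$ and its graphing are fixed, and $b=b(R)$. The unitary $u_i\in W^*([0,1],R)$ implements $\alpha_i$. For $g$ in the free group $\mathbb F$ on $n$ letters, $|g|$ is its length, and $\alpha_g,u_g,\dots$ are the corresponding products.

An action $\sigma$ of $\mathbb F$ on a set $Y$ defines a graph with edge set $E=Y\times\{1,\dots,n\}$, the edge $(y,i)$ going from $y$ to $\sigma_iy$. A pair $(y,g)$ defines a path from $y$ to $\sigma_gy$. Put
\[
\cL_k(\sigma)=\{(y,g):|g|\leq k,\ \sigma_gy=y\}.
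\]
A \emph{connection} on a graph is a map $V$ from its edges to a group. Its holonomy $V(c)$ along a path $c$ is the product of the $V(e)^{\pm1}$, written from right to left. We say that $V$ is \emph{flat} on a loop $c$ if $V(c)=1$.

\begin{defn}\label{def:fp}
$R$ is \emph{finitely presented} if there are measurable sets $A_g\subset\Fix\alpha_g$, $g\in\mathbb F$, with $\sum_g\lambda(A_g)<\infty$, such that the graph of almost every orbit becomes simply connected when discs are attached along the loops $(x,g)$, $x\in A_g$.
\end{defn}

This does not depend on the finite graphing, since the usual Tietze moves add one disc for each old or new edge. The same moves show that a treeable relation with a finite graphing is finitely presented.

\subsection{Finite models.}\label{sec:models}
A tuple $\sigma\in\Sym(N)^n$ acts on $[0,1]$ by permuting $N$ equal intervals. Set
\[
\dist_k(\sigma)=\sum_{|g|\leq k}\Big(\int_0^1|\sigma_gx-\alpha_gx|\,dx+\lambda(\Fix\sigma_g\,\triangle\,\Fix\alpha_g)\Big).
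\]
The relation $R$ is \emph{sofic} if $\inf_\sigma\dist_k(\sigma)=0$ for all $k$. This is the definition of \cite{EL}, with the vertices sorted by their labels. If $\dist_k(\sigma)\to0$ and $|g|\leq k$, then $F\circ\sigma_g\to F\circ\alpha_g$ in $L^2$ for every $F\in B$, as one sees by approximating $F$ by continuous functions.

A $\Sym(q)$-valued connection on the graph of $\sigma$ defines a $q$-fold cover. We regard the cover as $\sigma'\in\Sym(Nq)^n$, each fiber being a subdivision of one of the $N$ intervals. If the connection is flat on all but $\eta N$ loops of $\cL_k(\sigma)$, then
\begin{equation}\label{eq:cover}
\dist_k(\sigma')\leq\dist_k(\sigma)+\eta+C_k/N,
\end{equation}
where $C_k$ is the number of words of length at most $k$. Taking $q$ disjoint copies does not change $\dist_k$. Appending fewer than $N$ fixed points to these copies changes it by $o(1)$ as $q\to\infty$. We call this \emph{padding}; it turns one model into models of all large sizes.

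\subsection{$L^2$-Betti numbers.}
Let $D_k^\sigma:\ell^2(E)\to\ell^2(\cL_k(\sigma))$ take signed sums along loops. There is a constant $c_k\geq2$ with $\|D_k^\sigma\|^2\leq c_k$ for every action $\sigma$. The operators $D_k^*D_k$ on the orbits of $\alpha$ have a spectral measure $\nu_k$ on $[0,c_k]$, of total mass $n$, with respect to the von Neumann trace.

The kernels of the $D_k$ decrease to the space of square-summable gradients. This space is the orthogonal sum of the closure of the gradients of $\ell^2$ functions and the space of gradients of harmonic Dirichlet functions. The two summands have dimensions $1-\beta_0(R)$ and $\beta_1(R)$ \cite{Ga02,Ga05}, where $\beta_0(R)=\int|[x]_R|^{-1}dx$. Thus
\begin{equation}\label{eq:betti}
\nu_k(\{0\})\downarrow b\qquad(k\to\infty).
\end{equation}
Given a polynomial $p$, there is $L$ such that the diagonal entries of $p(D_k^*D_k)$ at the edges $(y,i)$ depend only on which words of length at most $L$ fix $y$. Hence
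\begin{equation}\label{eq:moments}
\Big|\frac1N\Tr p\big((D_k^\sigma)^*D_k^\sigma\big)-\int p\,d\nu_k\Big|\leq 2n\dist_L(\sigma)\sup_{[0,c_k]}|p|.
\end{equation}
The next lemma is L\"uck's argument \cite{Lu94}.

\begin{lem}\label{lem:luck}
Given $k$ and $\eta>0$, there are $L$ and $\gamma>0$ such that $\dim\ker D_k^\sigma\geq(b-\eta)N$ whenever $\sigma\in\Sym(N)^n$ and $\dist_L(\sigma)<\gamma$.
\end{lem}

\begin{proof}
The matrix $(D_k^\sigma)^*D_k^\sigma$ is integral, so the product of its nonzero eigenvalues is at least $1$. For $s<1$ it therefore has at most $nN\log c_k/\log(1/s)$ eigenvalues in $(0,s]$. Choose $s$ so that this is less than $\eta N/3$. Choose $p(x)=(1-x/c_k)^m$ with $np(s)<\eta/3$. Then $\Tr p((D_k^\sigma)^*D_k^\sigma)\leq\dim\ker D_k^\sigma+2\eta N/3$. Since $\int p\,d\nu_k\geq b$, the claim follows from \eqref{eq:moments}.
\end{proof}

\subsection{Microstates and free dimension.}
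We recall the definitions in \cite[\S3, \S5]{Sh}; statement numbers refer to the arXiv version. A $U(d)$-connection $V$ on the graph of $\sigma\in\Sym(N)^n$ is the same thing as a tuple of unitaries $V_i\in\sigma_i\cdot U(d)^{\oplus N}$, where $V_i$ maps block $y$ to block $\sigma_iy$ by $V(y,i)$. Then $\EE_N(V_g)(y)$ equals $\tr V(y,g)$ if $\sigma_gy=y$, and $0$ otherwise.

\emph{Test data} $\cT$ consist of finitely many elements of $B$, a bound on length, and two positive tolerances. For a tuple $v$ normalizing $B$, the set $\Gamma^\sigma(v;\cT,d)$ consists of the connections whose $*$-moments, with these coefficients and up to this length, agree with those of $v$ to within the first tolerance, outside a set of measure at most the second. Since $N$ tends to infinity, it is immaterial whether an element $F\in B$ is replaced here by $\EE_NF$. One sets
\[
\chi(v\btw B)=\inf_{\cT}\limsup_{N\to\infty}\limsup_{d\to\infty}\frac1{Nd^2}\sup_\sigma\log\mu\big(\Gamma^\sigma(v;\cT,d)\big).
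\]
For the entropy $\chi(v:w\btw B)$ in the presence of $w$, one projects the microstates of $(v,w)$ to the coordinates of $v$. For $\chi^\omega$, one uses ultrafilter limits in $N$ and $d$.

Let $w_1(t),\dots,w_n(t)$ be distributed as free unitary Brownian motion $w(t)$ at time $t$. They are taken to commute with $B$, to be independent from $B$, and to be free with amalgamation over $B$ from each other and from $u$. Put $v_i(t)=w_i(t)u_i$. Each version of $\delta(R)$ is $n$ minus a lower limit, or an ultrafilter limit, as $t\to0$, of a ratio $\chi_t/\log t^{1/2}$. Here $\chi_t$ is $\chi$ or $\chi^\omega$ of $v(t)$, in the presence of the $w_i(t)$ or not. In all cases
\[
\chi_t^-\leq\chi_t\leq\chi_t^+,
\]
where $\chi_t^+=\chi(v(t)\btw B)$, and $\chi_t^-$ is the entropy in the presence of the $w_i(t)$ defined with lower limits in $N$ and $d$. We use the facts
\begin{equation}\label{eq:bm}
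\|w(t)-1\|=O(t^{1/2}),\qquad \lim_{t\to0}\frac{\chi(w(t))}{\log t^{1/2}}=1;
\end{equation}
see \cite{Bi} and \cite[proof of Proposition 5.3]{Sh}. By the large deviation theorem of \cite{HP}, if $\Omega_d\subset U(d)$ is the set of unitaries with finitely many prescribed moments close to those of $w(t)$, then
\begin{equation}\label{eq:ldp}
\liminf_{d\to\infty}d^{-2}\log\mu(\Omega_d)\geq\chi(w(t)).
\end{equation}

\subsection{RFRS groups.}
A group $G$ is RFRS \cite{Ag} if it has a chain $G=G_0\geq G_1\geq\cdots$ of finite-index normal subgroups with trivial intersection, such that $G_{j+1}$ contains the kernel of $G_j\to H_1(G_j;\Q)$. Let $G$ be finitely generated, RFRS and nontrivial. We need three results.

\smallskip
\noindent(A) The group $G$ is torsion-free and satisfies the Atiyah conjecture \cite{Sc,Ki}. So $\Q G$ lies in the Linnell skew field $\cD(G)$, and rank over $\cD(G)$ is von Neumann rank. By \cite{Lu94}, the rank of a matrix over $\Q G$ is the limit of the ranks of its reductions to $G/G_j$, divided by $[G:G_j]$. Restriction to a subgroup of finite index multiplies ranks by the index.

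\smallskip
\noindent(B) If $H\leq G$ and $\psi:H\to\Z$ is onto with kernel $P$, then $\cD(H)$ is the Ore field of fractions of the twisted Laurent polynomial ring $\cD(P)*\Z$ \cite[Lemma 10.69]{Lu02}. Consequently, vectors over $\Q H$ whose parts of highest $\psi$-degree are linearly independent over $\cD(P)$, after translation to degree $0$, are linearly independent over $\cD(H)$. (Clear denominators in a dependence and take the highest degree.)

\smallskip
\noindent(C) Let $M$ be a square matrix over $\Q G$ that is invertible over $\cD(G)$. Then there are a finite-index subgroup $H$ and a surjection $\psi:H\to\Z$ such that $M$, viewed as a matrix over $\Q H$, is invertible over the Novikov ring. This is the ring of series $\sum_{h\in H}a_hh$ having, for each $c$, only finitely many terms with $\psi(h)\geq c$. The statement is \cite[Theorem 5.2]{Ki} for the two-term complex defined by $M$. That theorem gives a nonempty open symmetric set of real characters of $H$, from which we choose a nonzero rational one and rescale it.

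\section{Free Labellings of Finite Covers.}

A \emph{free labelling} of a graph is a set $S$ of edges, together with a connection $f$ with values in the free group $F(S)$, such that $f(e)=e$ for $e\in S$. For a finite $2$-complex $K$, let $Z^1(K)$ be the space of rational cellular $1$-cocycles, and put
\[
\zeta(K)=\inf_{K'}\frac{\dim Z^1(K')}{\deg(K'\to K)}.
\]
The infimum is over finite covers of constant degree. Neither $K$ nor $K'$ need be connected.

\begin{thm}\label{thm:cover}
Let $K$ be a finite $2$-complex and $\eta>0$. There are a finite cover $K'$, of some degree $q$, and a free labelling $(S,f)$ of its $1$-skeleton, such that $|S|\geq q\,\zeta(K)$ and $f$ is flat on the boundaries of all but at most $\eta q$ of the $2$-cells.
\end{thm}

\begin{proof}
We may assume that $K$ is connected and $H_1(K;\Q)\neq0$. Indeed, this can be arranged by adding some number $a$ of edges and no $2$-cells, which raises $\zeta$ by at least $a$. At the end we discard their $aq$ lifts, and send to $1$ the generators that correspond to discarded edges.

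\smallskip
\emph{Step 1: an RFRS group.} Let $\pi_0=\pi_1(K)$, and let $\pi_{j+1}$ be the kernel of
\[
\pi_j\to\big(H_1(\pi_j;\Z)/\text{torsion}\big)\otimes\Z/(j+1)!.
\]
These are characteristic subgroups of finite index. Let $K_j$ be the corresponding covers, and put $\pi_\infty=\bigcap\pi_j$. The class of an element of $\pi_\infty$ in $H_1(\pi_j;\Z)/\text{torsion}$ is divisible by $(i+1)!$ for every $i\geq j$, so it vanishes. Thus $\pi_\infty$ is rationally null-homologous in each $K_j$. It follows that $G=\pi_0/\pi_\infty$ is a nontrivial RFRS group, with chain $\pi_j/\pi_\infty$.

Let $Y$ be the $1$-skeleton of the $G$-cover of $K$, and let $E$ be the set of edges of $K$. The finitely supported rational $1$-cycles of $Y$ form a submodule $Z\subset(\Q G)^E$. Let $\rho$ be the dimension of its span over $\cD(G)$, and choose $\rho$ independent elements of $Z$. All their translates project to boundaries in $K_j$. The space of $1$-boundaries of $K_j$ has dimension
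\[
[\pi_0:\pi_j]\,|E|-\dim Z^1(K_j)\leq[\pi_0:\pi_j]\,(|E|-\zeta(K)).
\]
By (A), we get $\rho\leq|E|-\zeta(K)$.

\smallskip
\emph{Step 2: heights.} The chosen cycles are the rows of a matrix having a $\rho\times\rho$ submatrix $M$ that is invertible over $\cD(G)$. Take $H$ and $\psi$ from (C), and put $P=\ker\psi$. Divide the $H$-orbits of edges of $Y$ into the set $E_1$ of those lying over the columns of $M$, and the set $E_0$ of the others. Then
\begin{equation}\label{eq:count}
|E_1|=[G:H]\rho,\qquad |E_0|\geq[G:H]\,\zeta(K).
\end{equation}
By (A), the span of $Z$ over $\cD(H)$ has dimension $|E_1|$.

Choose a representative $\tilde e$ of each orbit $e$, and give the edge $h\tilde e$ the \emph{height} $\psi(h)$. Truncating the Novikov inverse of $M$ sufficiently far down gives a matrix $M'$ over $\Q H$ such that $M'M-I$ has only terms of negative degree. Multiplying our cycles by $M'$, we obtain for each $e\in E_1$ a finite cycle $z_e\in Z$ whose $E_1$-part is $\tilde e$ plus edges of negative height. These finitely many cycles involve finitely many $E_0$-edges. Replacing the representatives of the orbits in $E_0$ by sufficiently high translates, we may assume that
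\begin{equation}\label{eq:ze}
z_e=\tilde e+(\text{edges of negative height}),\qquad e\in E_1.
\end{equation}

We claim that \emph{every nonzero $z\in Z$ has an $E_1$-edge among its edges of maximal height.} Otherwise the top part of $z$ is nonzero and supported on $E_0$-edges. By \eqref{eq:ze} and (B), the cycles $z$ and $z_e$, $e\in E_1$, are then independent over $\cD(H)$. This is impossible, since $Z$ spans a space of dimension $|E_1|$.

\smallskip
\emph{Step 3: a tree.} Let $Y_-$ be the subgraph consisting of all vertices of $Y$ and all edges of height at most $0$. Let $Y_+$ be obtained from $Y_-$ by adding the $E_0$-edges of positive height.

By \eqref{eq:ze}, the endpoints of any $E_1$-edge are joined by a path of strictly lower edges. Induction on the height shows that the endpoints of every edge of $Y$ are joined in $Y_+$. So $Y_+$ is connected. By the claim in Step 2, every simple closed path in $Y_+$ lies in $Y_-$. Therefore, collapsing each component of $Y_-$ to a point turns $Y_+$ into a tree $T$. The edges of $T$ are the $E_0$-edges of positive height.

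The group $P$ preserves heights and so acts on $T$. Label each oriented edge of $T$ by its $P$-orbit, regarded as a free generator. For an edge $e$ of $Y$, let $f(e)$ be the holonomy of these labels along the path in $T$ joining the images of the endpoints of $e$. The connection $f$ is $P$-invariant. It is flat on every closed path of $Y$, because $T$ is a tree. Hence it descends to the cover $\bar K$ of $K$ with $1$-skeleton $Y/P$. There it is flat on every $2$-cell, and it sends each $E_0$-edge of positive height to the corresponding generator.

\smallskip
\emph{Step 4: cutting.} The group $H/P=\Z$ acts on $\bar K$ by shifting heights. Put $K'=\bar K/m\Z$, a cover of degree $q=m[G:H]$. Each edge of $K'$ has a unique lift to $\bar K$ with height in $[1,m]$. Give it the label of this lift, after sending the generators of height greater than $m$ to $1$. The result is a free labelling in which $S$ is the set of all $E_0$-edges of $K'$. By \eqref{eq:count}, $|S|=m|E_0|\geq q\,\zeta(K)$.

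The labelling is flat on each $2$-cell having a lift whose boundary edges all have heights in $[1,m]$. The number of other $2$-cells is bounded independently of $m$. It remains to take $m$ large.
\end{proof}

We now apply this to models of $R$.

\begin{defn}\label{def:free}
$R$ has \emph{free models of rank $\theta$} if, for all $k$ and $\eta>0$, there are $\sigma\in\Sym(N)^n$ with $\dist_k(\sigma)<\eta$ and a free labelling $(S,f)$ of its graph, such that $|S|\geq(\theta-\eta)N$ and $f$ is flat on all but $\eta N$ loops of $\cL_k(\sigma)$.
\end{defn}

In that case such models exist for all sufficiently large $N$. To see this, pad, using separate generators on separate copies and trivial labels at the added fixed points.

\begin{prop}\label{prop:free}
If $R$ is sofic, it has free models of rank $1-\beta_0(R)$. If $R$ is also finitely presented, it has free models of rank $b(R)$.
\end{prop}

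\begin{proof}
Fix a sequence of models $\sigma$ with $N\to\infty$ and $\dist_k(\sigma)\to0$ for every $k$. For the first assertion, let $S$ be a spanning forest, and label each edge by the path in $S$ between its endpoints. This labelling is flat on all loops, and $|S|/N$ is the average of $1-|\mathbb Fy|^{-1}$. Whether an orbit has a given finite size is determined by finitely many fixed-point conditions. Hence $|S|/N\to1-\beta_0(R)$.

For the second assertion, fix $k$, $\eta$, and sets $A_g$ as in Definition \ref{def:fp}. Choose $k_0$ with $\sum_{|g|>k_0}\lambda(A_g)<\eta$. Take $L\geq k,k_0$ and $\gamma<\eta$ for which Lemma \ref{lem:luck} holds with $k_0$ and $\eta$.

Let $|g|\leq L$. Simple connectivity means that for almost every $x\in\Fix\alpha_g$ there is an identity
\[
g=\prod_j h_j^{-1}g_j^{\pm1}h_j\quad\text{in }\mathbb F,\qquad\text{with }\alpha_{h_j}x\in A_{g_j}\text{ for all }j.
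\]
There are countably many such identities. Choose finitely many that cover all the sets $\Fix\alpha_g$, $|g|\leq L$, apart from exceptional sets of total measure less than $\gamma/4$. Let $J$ be the finite set of words $g_j$ that occur in them. For $g\in J$, choose unions of intervals $A_g^\sigma\subset\Fix\sigma_g$ with $\lambda(A_g^\sigma\triangle A_g)\to0$.

Attach discs to the graph of $\sigma$ along all loops in $\cL_{k_0}(\sigma)$, and along the loops $(y,g)$ with $g\in J$, $|g|>k_0$ and $y\in A_g^\sigma$. Far enough along the sequence, there are fewer than $\eta N$ discs of the second kind. Moreover, the chosen identities show that all but $\gamma N/2$ loops of $\cL_L(\sigma)$ are null-homotopic. Attach a disc along each of these null-homotopic loops as well, and call the resulting complex $K$. These last discs impose no further equations on the cocycles of any cover. We may also assume that $\dist_L(\sigma)+C_L/N<\gamma/2$.

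Let $K'$ be any cover of $K$, of degree $q$, with $1$-skeleton given by $\sigma'$. By \eqref{eq:cover}, $\dist_L(\sigma')<\gamma$. So $\dim\ker D_{k_0}^{\sigma'}\geq(b-\eta)Nq$. The lifts of the discs of the second kind impose at most $\eta Nq$ more equations. Hence
\[
\zeta(K)\geq(b-2\eta)N.
\]

Now take $K'$ and $(S,f)$ from Theorem \ref{thm:cover}. Then $|S|\geq(b-2\eta)Nq$ and $\dist_k(\sigma')<\eta$. Every loop of $\cL_k(\sigma')$ is a lift of a loop of $\cL_k(\sigma)$, so all but $\gamma Nq/2$ of them bound $2$-cells. Thus $f$ is flat on all but $2\eta Nq$ of them. Since $\eta$ was arbitrary, the proof is complete.
\end{proof}

\section{A Lower Estimate for $\chi(\cdots:\cdots\btw B)$.}

\begin{prop}\label{prop:lower}
If $R$ has free models of rank $\theta$, then for all $t>0$
\[
\chi_t^-\geq(n-\theta)\,\chi(w(t)).
\]
\end{prop}

\begin{proof}
Fix $t$ and test data $\cT$. For $k$ large, $\eta$ small and any sufficiently large $N$, take $\sigma$ and $(S,f)$ as in Definition \ref{def:free}. Each $h\in U(d)^S$ defines a homomorphism $F(S)\to U(d)$, and so a connection $U^h$ with $U^h|_S=h$. For $|g|\leq k$, the function $\EE_N(U_g^h)$ equals the indicator of $\Fix\sigma_g$ outside a set of measure $\eta$. Hence it is close in measure to $\EE_B(u_g)$, uniformly in $h$ and $d$.

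Let $\Omega_d$ be as in \eqref{eq:ldp}. Choose $h$ according to Haar measure and, independently, choose $W$ uniformly in $\Omega_d^E$. Let $W_i$ be the block-diagonal matrix with block $W(y,i)$ at $\sigma_iy$. The tuple $V_i=W_iU_i^h$ corresponds to the connection $V(e)=W(e)U^h(e)$.

We claim that $(V,W)$ is a $\cT$-microstate for $(v(t),w_1(t),\dots,w_n(t))$ with probability at least $1/2$, if the parameters are suitably chosen and $d$ is large. The matrices $W(e)$ are independent and their laws are invariant under conjugation. By Voiculescu's theorem \cite{Vo}, with probability tending to $1$ uniformly in $h$, they are $*$-free from each other and from the blocks of $U^h$, up to any fixed order and accuracy.

Suppose for a moment that this freeness were exact and that each $W(e)$ were distributed as $w(t)$. Then the $W_i$ would be independent from $\Delta_N$, and free with amalgamation over $\Delta_N$ from each other and from $U^h$; compare \cite[Lemmas 2.7--2.9]{Sh}. Indeed, a diagonal entry of an alternating product of centered elements expands into alternating centered products, because an off-diagonal entry separates blocks of the $W_i$ with different indices. Each of the finitely many mixed moments to be tested would then be a fixed polynomial in the moments of $w(t)$ and in translates, under finitely many $\sigma_{g'}$, of the test functions and of the $\EE_N(U_g^h)$. The corresponding moment of $(u,w_1(t),\dots,w_n(t))$ is the same polynomial with $\alpha$ and $\EE_B(u_g)$ in their place. By \S\ref{sec:models}, the two are as close in measure as we wish when $k$ is large and $\eta$ is small. Taking the moment conditions defining $\Omega_d$ sufficiently strict, and then $d$ large, proves the claim.

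On $S$ we have $V(e)=W(e)h(e)$, so $V|_S$ is Haar distributed. Conditionally on $h$ and $W|_S$, the remaining coordinates of $V$ have density at most $\mu(\Omega_d)^{-(nN-|S|)}$. So the law of $V$ has density at most this number. By the claim, the projected set of microstates has measure at least
\[
\tfrac12\,\mu(\Omega_d)^{nN-|S|}\geq\tfrac12\,\mu(\Omega_d)^{(n-\theta+\eta)N}.
\]
Take logarithms, divide by $Nd^2$, and use \eqref{eq:ldp}. Then let $N\to\infty$ and $\eta\to0$.
\end{proof}

\section{An Upper Estimate for $\chi(\cdots\btw B)$.}

For a $U(d)$-connection $V$ on the graph of $\sigma$, put
\[
\cH_L(V)=\sum_{c\in\cL_L(\sigma)}\|V(c)-1\|_2^2.
\]

\begin{lem}\label{lem:energy}
Given $L$ and $\gamma>0$, there are $C$ and $t_0>0$ with the following property. For each $t<t_0$ there are test data $\cT$ such that, for all large $N$ and all $d$, if $V\in\Gamma^\sigma(v(t);\cT,d)$, then
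\[
\dist_L(\sigma)<\gamma\qquad\text{and}\qquad\cH_L(V)\leq CtN.
\]
\end{lem}

\begin{proof}
Let $|g|\leq L$ and $\iota(x)=x$. We have $v_g^*\iota v_g=\iota\circ\alpha_g$, while the corresponding matrix moment is $\iota\circ\sigma_g$ up to $1/N$. So suitable test data make $\int|\sigma_gx-\alpha_gx|\,dx$ as small as we wish. This also makes $\lambda(\Fix\sigma_g\setminus\Fix\alpha_g)$ as small as we wish, since $|\alpha_gx-x|>0$ off $\Fix\alpha_g$.

If $p$ is the indicator of $\Fix\alpha_g$, then $u_gp=p$, so $\|(v_g-1)p\|=O(t^{1/2})$ by \eqref{eq:bm}. Hence $\Re\EE_B(v_g)\geq1-C't$ on $\Fix\alpha_g$, where $C'$ depends only on $L$. Take $t_0=1/(2C')$. Suitable test data ensure that
\[
\Re\EE_N(V_g)\geq1-2C't>0
\]
on $\Fix\alpha_g$, outside a set of arbitrarily small measure. At a point $y$ where this holds, $\sigma_gy=y$ and $\|V(y,g)-1\|_2^2\leq4C't$. Each remaining loop contributes at most $4$ to $\cH_L$, and we can arrange that there are at most $tN$ of them. Both assertions follow.
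\end{proof}

\begin{lem}\label{lem:volume}
Let $\eta>0$ and $\rho=n-b-\eta>0$. There are $L$, $\gamma>0$ and $s_0>0$ such that, for all $N$, all $d$, and all $\sigma\in\Sym(N)^n$ with $\dist_L(\sigma)<\gamma$,
\[
\mu\{V:\cH_L(V)\leq sN\}\leq e^{Nd^2}(s/s_0)^{\rho Nd^2/2},\qquad0<s\leq s_0.
\]
\end{lem}

\begin{proof}
By \eqref{eq:betti}, there are $k$ and $r>0$ such that $h(x)=x/(x+r)$ satisfies $\int h\,d\nu_k>n-b-\eta/4$. Choose a nonconstant polynomial $p$ with $p\leq h$ on $[0,c_k]$ that satisfies the same inequality. By \eqref{eq:moments}, choose $L\geq2k\deg p$ and $\gamma$ so that $\dist_L(\sigma)<\gamma$ implies
\begin{equation}\label{eq:untwisted}
\Tr p\big((D_k^\sigma)^*D_k^\sigma\big)\geq(n-b-\eta/2)N.
\end{equation}
Write $\cH=\cH_L$. Below, $C$ denotes constants depending on these choices, but not on $N$, $d$, $\sigma$ or $V$.

Give the space $\mathfrak u$ of skew-adjoint $d\times d$ matrices the inner product $\Re\tr(x^*y)$. For $\xi\in\mathfrak u^E$, let $\partial_\xi$ be the derivative along $V(e)\mapsto\exp(\varepsilon\xi(e))V(e)$. Define $A=A_V:\mathfrak u^E\to\mathfrak u^{\cL_L(\sigma)}$ by
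\[
(A\xi)(c)=(\partial_\xi V(c))\,V(c)^{-1}.
\]
This is the signed sum of the $\xi(e)$ over the edges of $c$, each conjugated by the holonomy along $c$ from the terminal vertex of $e$ to the base point. Thus $A$ is obtained from $D_L^\sigma$ by replacing each summand $\pm1$ by an operator $\pm\Ad(\text{holonomy})$. In particular $\|A\|\leq C$. The operator $A_k$ formed by the rows in $\cL_k(\sigma)$ satisfies $\|A_k\|^2\leq c_k$, if $c_k$ is taken from the Schur test.

\smallskip
\emph{Step 1: a trace estimate.} The trace of $\Ad U$ on $\mathfrak u$ is $d^2|\tr U|^2$. Expanding in closed paths gives
\[
\Tr p(A_k^*A_k)=d^2\sum_{c\in\cL_L(\sigma)}a_c\,|\tr V(c)|^2,
\]
where the $a_c$ do not depend on $V$ and $|a_c|\leq C$. Taking $V=1$ shows that $\sum a_c$ is the left side of \eqref{eq:untwisted}. Also $1-|\tr V(c)|^2\leq2\|V(c)-1\|_2$. Since $A^*A\geq A_k^*A_k$ and $h$ is operator monotone, Cauchy--Schwarz yields
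\begin{equation}\label{eq:trace}
\Tr h(A^*A)\geq\Tr p(A_k^*A_k)\geq Nd^2\Big(n-b-\frac\eta2-C\sqrt{\cH/N}\Big).
\end{equation}

\smallskip
\emph{Step 2: a vector field.} Put
\[
\Phi(c)=\tfrac12\big(V(c)-V(c)^*\big),\qquad Q=A^*(AA^*+r)^{-1},\qquad X=Q\Phi.
\]
Then $\|\Phi\|^2\leq\cH$, and differentiating $2-2\Re\tr V(c)$ gives $\partial_\xi\cH=2\langle A\xi,\Phi\rangle$. Hence
\begin{equation}\label{eq:XH}
\partial_X\cH=2\langle h(AA^*)\Phi,\Phi\rangle\leq2\cH.
\end{equation}

Let $\xi$ run through an orthonormal basis of $\mathfrak u^E$ made of one copy of an orthonormal basis of $\mathfrak u$ for each edge. Then $\dv X=\sum_\xi\langle\partial_\xi X,\xi\rangle$, and
\[
\partial_\xi X=QA\xi+J\xi,\qquad J\xi=Q(\partial_\xi\Phi-A\xi)+(\partial_\xi Q)\Phi.
\]
The first term contributes $\Tr h(A^*A)$ to the divergence. We claim that
\begin{equation}\label{eq:J}
\sum_\xi\|J\xi\|^2\leq Cd^2\cH.
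\end{equation}

An orthonormal basis $(x)$ of $\mathfrak u$ satisfies $\sum x^*x=\sum xx^*=d^2\cdot1$. So for unitaries $U,U'$ and any matrix $F$,
\begin{equation}\label{eq:casimir}
\sum_x\|UxU'F\|_2^2=\sum_x\|FUxU'\|_2^2=d^2\|F\|_2^2.
\end{equation}
The $c$-component of $\partial_\xi\Phi-A\xi$ is the skew-adjoint part of $(A\xi)(c)(V(c)-1)$. Each loop has at most $L$ edges and $\|Q\|\leq C$. So \eqref{eq:casimir} gives the bound \eqref{eq:J} for the first summand of $J$.

By the resolvent identity, $(\partial_\xi Q)\Phi$ is a sum of three terms of the form $M(\partial_\xi A)F$ or $M(\partial_\xi A)^*F$. Here $M$ and $F$ do not depend on $\xi$, and $\|M\|\leq C$, $\|F\|\leq C\|\Phi\|$. Each component of $(\partial_\xi A)F$ or $(\partial_\xi A)^*F$ is a sum of boundedly many commutators, of a unitary conjugate of a component of $\xi$ with a unitary conjugate of a component of $F$. Each component of $F$ occurs boundedly many times, and is paired with boundedly many edges. By \eqref{eq:casimir}, the sum over $\xi$ of the squared norms is at most $Cd^2\|F\|^2$. This proves \eqref{eq:J}.

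There are $nNd^2$ basis vectors, so $|\Tr J|\leq Cd^2\sqrt{N\cH}$. Together with \eqref{eq:trace}, this gives
\begin{equation}\label{eq:div}
\dv X\geq Nd^2\Big(n-b-\frac\eta2-C\sqrt{\cH/N}\Big).
\end{equation}

\smallskip
\emph{Step 3: integration by parts.} Let $I(s)=\int e^{-d^2\cH/s}d\mu$, and let $m(s)$ be the mean of $\cH/N$ for the probability measure $I(s)^{-1}e^{-d^2\cH/s}d\mu$. The integral of $\dv(e^{-d^2\cH/s}X)$ against $\mu$ vanishes. By \eqref{eq:XH}, \eqref{eq:div} and Jensen's inequality,
\[
2m(s)/s\geq n-b-\eta/2-C\sqrt{m(s)}.
\]
Choose $s_0$ with $C\sqrt{ns_0}\leq\eta/2$. For $s\leq s_0$ we must have $m(s)\geq\rho s/2$: otherwise the right side would be at least $\rho$ and the left side less than $\rho$. Therefore
\[
\frac{d}{ds}\log I(s)=\frac{Nd^2m(s)}{s^2}\geq\frac{\rho Nd^2}{2s},\qquad s\leq s_0.
\]
As $I(s_0)\leq1$, we get $I(s)\leq(s/s_0)^{\rho Nd^2/2}$. Finally, $\mu\{\cH\leq sN\}\leq e^{Nd^2}I(s)$.
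\end{proof}

\begin{prop}\label{prop:upper}
For every $\eta>0$ there is $C_\eta$ such that, for all small $t$,
\[
\chi_t^+\leq(n-b-\eta)\log t^{1/2}+C_\eta.
\]
If $R$ is not sofic, then $\chi_t^+=-\infty$ for all small $t$.
\end{prop}

\begin{proof}
If $n-b-\eta\leq0$, the inequality follows from $\chi_t^+\leq0$. Otherwise take $L$ and $\gamma$ from Lemma \ref{lem:volume}, apply Lemma \ref{lem:energy}, and put $s=Ct$. If $R$ is not sofic, there are $L$ and $\gamma$ for which no $\sigma$ has $\dist_L(\sigma)<\gamma$. Lemma \ref{lem:energy} then gives test data with no microstates for large $N$.
\end{proof}

\section{Free Dimension, Cost and Sofic Dimension.}

\begin{proof}[Proof of the Theorem]
Since $\log t^{1/2}<0$, Proposition \ref{prop:upper} gives $\delta(R)\leq b$ in general, and $\delta(R)=-\infty$ if $R$ is not sofic. By Proposition \ref{prop:lower} and \eqref{eq:bm}, free models of rank $\theta$ give $\delta(R)\geq\theta$. Proposition \ref{prop:free} provides them with $\theta=1-\beta_0(R)$ in case (2), and with $\theta=b$ in case (3).
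\end{proof}

The proof shows that in case (3) the ratios $\chi_t/\log t^{1/2}$ converge as $t\to0$. The same is true for any sofic $R$ with a finite graphing and $\beta_1(R)=0$, where the two bounds in (2) coincide.

\begin{cor}
Let $R$ come from a free sofic action of a finitely presented group $G$. Then
\[
\delta(R)=1+\beta_1(G)-\beta_0(G)=\delta^*(G).
\]
\end{cor}

\begin{proof}
Take $A_g=[0,1]$ for the relators of $G$ and $A_g=\emptyset$ otherwise. The first equality follows from the Theorem and \cite{Ga02}. The second is the main result of \cite{MS}.
\end{proof}

This applies to Bernoulli shifts of infinite finitely presented sofic groups \cite{EL}, and to free profinite actions of finitely presented groups.

\subsection{Cost.}
By the Theorem, $\delta(R)=C(R)$ can hold only if $R$ is sofic and $b(R)=C(R)$. For finitely presented $R$ these conditions are also sufficient. The first can fail \cite{BCLV,Ma}. A failure of the second has been announced in \cite{OAI}, in the form of a Bernoulli action with $\beta_1=0$ and cost greater than $1$ (see the discussion in \cite{DS}). Granting that result, which is used nowhere else in this paper, its orbit relation has $\delta(R)\leq1<C(R)$.

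\subsection{Sofic dimension.}
For an ergodic $R$ with a finite graphing, Dykema, Kerr and Pichot \cite{DKP} define lower and upper sofic dimensions $\underline s(R)\leq s(R)$. One counts the approximately multiplicative, approximately trace-preserving maps from the partial isomorphisms of $R$ to partial permutations of $M$ points, up to agreement on a finite dynamical generating set. The logarithm of the count is divided by $M\log M$. They prove that the result does not depend on the generating set and that $s(R)\leq C(R)$.

\begin{cor}
If $R$ is ergodic, sofic and finitely presented, then
\[
\delta(R)=1+\beta_1(R)\leq\underline s(R)\leq s(R)\leq C(R).
\]
\end{cor}

\begin{proof}
Only the first inequality remains to be proved. We may assume that the $\alpha_i$ are distinct, different from the identity, and contained in the dynamical generating set. Fix the finite set of partial isomorphisms to be tested and the tolerance. Up to sets of small measure, each of these partial isomorphisms is given by finitely many words $\alpha_g$ on finitely many sets. Given $\sigma$, use the words $\sigma_g$ on unions of intervals approximating these sets, and discard the points where injectivity fails. If $k$ and the size of $\sigma$ are large and $\dist_k(\sigma)$ is small, this defines a map of the required kind with $\alpha_i\mapsto\sigma_i$.

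Now take $\sigma$ and $(S,f)$ as in Definition \ref{def:free}, with $\theta=b$, $k$ and $N$ large, and $\eta$ small. Every element of $\Sym(q)^S$ defines through $f$ a $q$-fold cover of $\sigma$. These covers are distinct tuples of permutations, and by \eqref{eq:cover} all of them have small $\dist_k$. After appending fewer than $N$ fixed points, we obtain at least $(q!)^{|S|}$ maps for every large $M$, where $q=\lfloor M/N\rfloor$. Since
\[
\lim_{M\to\infty}\frac{|S|\log q!}{M\log M}=\frac{|S|}N\geq b-\eta,
\]
the inequality follows.
\end{proof}

\subsection{Infinite presentations and groups.}\label{sec:open}
We do not know whether $\delta(R)=b(R)$ for every sofic $R$ with a finite graphing. Finite presentation enters only in Proposition \ref{prop:free}. Lemma \ref{lem:luck} controls the equations given by loops of length at most $k_0$, on covers in which much longer loops stay closed. The discs that keep those longer loops closed impose equations of their own, and finite presentation is what makes them few.

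It also remains open whether $\delta_0(G)=b(G)$ for finitely presented sofic groups. Our microstates normalize $\Delta_N$ and have about $b(G)Nd^2$ parameters. Voiculescu's dimension of the group is normalized by $N^2d^2$, so they give no information about it.

\begin{thebibliography}{BCLV}

\bibitem[Ag]{Ag} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem[BP]{BP} B. Baumslag and S. Pride, \emph{Groups with two more generators than relators}, J. London Math. Soc. \textbf{17} (1978), 425--426.

\bibitem[Bi]{Bi} P. Biane, \emph{Free Brownian motion, free stochastic calculus and random matrices}, Fields Inst. Commun. \textbf{12} (1997), 1--19.

\bibitem[BCLV]{BCLV} L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, \emph{The Aldous--Lyons conjecture I: subgroup tests}, arXiv:2408.00110; and its sequel by L. Bowen, M. Chapman and T. Vidick.

\bibitem[BDJ]{BDJ} N. Brown, K. Dykema and K. Jung, \emph{Free entropy dimension in amalgamated free products}, Proc. London Math. Soc. \textbf{97} (2008), 339--367.

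\bibitem[CS]{CS} A. Connes and D. Shlyakhtenko, \emph{$L^2$-homology for von Neumann algebras}, J. Reine Angew. Math. \textbf{586} (2005), 125--168.

\bibitem[Da]{Da} Y. Dabrowski, \emph{A free stochastic partial differential equation}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{50} (2014), 1404--1455.

\bibitem[DS]{DS} M. Donoso-Echenique and E. Silva, \emph{The first $\ell^2$-Betti number, cost and rank gradient of few-relator random groups}, arXiv:2610.29502.

\bibitem[DKP]{DKP} K. Dykema, D. Kerr and M. Pichot, \emph{Orbit equivalence and sofic approximation}, arXiv:1102.2556.

\bibitem[EL]{EL} G. Elek and G. Lippner, \emph{Sofic equivalence relations}, J. Funct. Anal. \textbf{258} (2010), 1692--1708.

\bibitem[Ga1]{Ga02} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES \textbf{95} (2002), 93--150.

\bibitem[Ga2]{Ga05} D. Gaboriau, \emph{Invariant percolation and harmonic Dirichlet functions}, Geom. Funct. Anal. \textbf{15} (2005), 1004--1051.

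\bibitem[HJK]{HJK} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, \emph{Vanishing first cohomology and strong $1$-boundedness for von Neumann algebras}, preprint, 2021.

\bibitem[HP]{HP} F. Hiai and D. Petz, \emph{A large deviation theorem for the empirical eigenvalue distribution of random unitary matrices}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{36} (2000), 71--85.

\bibitem[Ju]{Ju} K. Jung, \emph{The rank theorem and $L^2$-invariants in free entropy: global upper bounds}, preprint, 2016.

\bibitem[Ki]{Ki} D. Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020), 451--486; arXiv:1809.09386.

\bibitem[La]{La} M. Lackenby, \emph{A characterisation of large finitely presented groups}, J. Algebra \textbf{287} (2005), 458--473.

\bibitem[L\"u1]{Lu94} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

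\bibitem[L\"u2]{Lu02} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Ma]{Ma} A. Manzoor, \emph{There is an equivalence relation whose von Neumann algebra is not Connes embeddable}, arXiv:2502.06697.

\bibitem[MS]{MS} I. Mineyev and D. Shlyakhtenko, \emph{Non-microstates free entropy dimension for groups}, Geom. Funct. Anal. \textbf{15} (2005), 476--490.

\bibitem[OAI]{OAI} OpenAI, \emph{A group without fixed price}, preprint, October 2026, github.com/openai/math.

\bibitem[PW]{PW} A. Poulin and K. Wr\'obel, \emph{Cost of one-relator groups}, arXiv:2606.23506.

\bibitem[Sc]{Sc} T. Schick, \emph{Integrality of $L^2$-Betti numbers}, Math. Ann. \textbf{317} (2000), 727--750; erratum, \textbf{322} (2002), 421--422.

\bibitem[Sh1]{Sh} D. Shlyakhtenko, \emph{Microstates free entropy and cost of equivalence relations}, Duke Math. J. \textbf{118} (2003), 375--425; arXiv:math/9912224.

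\bibitem[Sh2]{Sh09} D. Shlyakhtenko, \emph{Lower estimates on microstates free entropy dimension}, Anal. PDE \textbf{2} (2009), 119--146.

\bibitem[Si]{Si} J.-C. Sikorav, \emph{Homologie de Novikov associ\'ee \`a une classe de cohomologie r\'eelle de degr\'e un}, th\`ese, Orsay, 1987.

\bibitem[Vo]{Vo} D. Voiculescu, \emph{A strengthened asymptotic freeness result for random matrices with applications to free entropy}, Internat. Math. Res. Notices (1998), no.~1, 41--63.

\end{thebibliography}

\end{document}
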